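\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\A}{\mathbf A}
\newcommand{\EE}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\co}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\LL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\N}{\mathrm N}
\newcommand{\p}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\As}{\mathrm{As}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\ord}{\mathrm{ord}}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[subsection]
\newtheorem{Prop}[Thm]{Proposition}
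\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\numberwithin{equation}{section}
\begin{document}
\title[Selmer groups over CM fields]{Selmer groups of elliptic curves over
multiple $\Z_p$-extensions of CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a modular elliptic curve without complex multiplication over a
totally real field, with good ordinary reduction above an odd prime $p$, and
let $K$ be a CM quadratic extension of that field. We prove that the Selmer
group of $E$ over the compositum of all $\Z_p$-extensions of $K$ is cotorsion,
as Mazur's conjecture predicts. The new case is that of sign $-1$, in which the
Selmer group over the anticyclotomic extension is not cotorsion. We also prove
that the $p$-adic $L$-function of an ordinary modular elliptic curve over any
CM field is nonzero. Both results rest on a nonvanishing theorem for
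anticyclotomic twists of $L$-functions which are not self-dual.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $F$ be a totally real field of degree $d$, let $K$ be a totally imaginary
quadratic extension of $F$, and let $E_{/F}$ be a modular elliptic curve
without complex multiplication. Fix a rational prime $p$ and a prime $\p$ of
$F$ above it, and put $e=[F_\p:\Q_p]$.

Write $C_\infty$ for the cyclotomic $\Z_p$-extension of $K$, and $D_\infty$ for
the anticyclotomic $\Z_p^e$-extension of $K$ unramified outside $\p$. Let
$K_\infty$ be any $\Z_p^r$-extension of $K$ containing $C_\infty D_\infty$, for
example the compositum of all $\Z_p$-extensions of $K$, and set
$\Lambda=\Z_p[[\Gal(K_\infty/K)]]$. If $L/K$ is algebraic, $X(L)$ denotes the
Pontryagin dual of the $p$-power Selmer group of $E$ over $L$.

Suppose for the moment that $E$ has good ordinary reduction above $p$. Mazur
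\cite{mazur} conjectured that $X(C_\infty)$ is a torsion Iwasawa module. This
would imply that $X(K_\infty)$ is a torsion $\Lambda$-module, which is the
first assertion of the main conjecture over $K_\infty$. The analytic
counterpart is that the $p$-adic $L$-function of $E$ over $K_\infty$ is
nonzero. For $F=\Q$ all of this follows from theorems of Kato \cite{kato} and
Rohrlich \cite{rohrlich-cyc}. For general $F$ one lacks both Kato's Euler
system and the nonvanishing of cyclotomic twists; the nonvanishing twists found
in \cite{rohrlich89} are ramified at auxiliary primes.

One may try to specialize to $D_\infty$ instead. For all but finitely many
characters $\chi$ of finite order of $\Gal(D_\infty/K)$, the sign in the
functional equation of $L(E/K,\chi,s)$ takes one value
$$
(-1)^\nu,\qquad \nu\in\{0,1\}
$$
(see Lemma \ref{root}). When $\nu=0$, work of Cornut--Vatsal \cite{CV} and
Nekov\'a\v r \cite{nek2} shows, under mild hypotheses, that $X(D_\infty)$ is
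already torsion. When $\nu=1$ the $p$-adic $L$-function vanishes identically on
$D_\infty$, and Heegner points prevent $X(D_\infty)$ from being torsion. The
derivative in the cyclotomic direction is then a $p$-adic height
\cite{disegni}. For abelian varieties with complex multiplication, Burungale
and Disegni \cite{BD} showed that this height is generically nonzero, but their
method depends on the complex multiplication.

Our main result makes no assumption on the sign, on the conductor of $E$, or on
the decomposition of $p$ in $K$.

\begin{Theorem}\label{A}
Suppose that $p$ is odd and that $E$ has good ordinary reduction at every prime
above $p$. Then $X(K_\infty)$ is a torsion $\Lambda$-module. If
$K_n\subset K_\infty$ is the subfield with $\Gal(K_n/K)\cong(\Z/p^n\Z)^r$, then
$$
\rank\, E(K_n)=O(p^{(r-1)n}).
$$
\end{Theorem}

Modularity is automatic when, for instance, $F$ is real quadratic \cite{FLS}.
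If $e=1$ the method gives the exact growth of the rank over abelian extensions
of odd degree, for every $p$ and every type of reduction.

\begin{Theorem}\label{B}
Suppose that $F_\p=\Q_p$, and let $D_n$ be the $n$-th layer of $D_\infty/K$.
For every abelian extension $F'/F$ of odd degree, the ranks of $E(F'D_n)$ and
of $X(F'D_n)$ are both equal to $\nu p^n+O(1)$.
\end{Theorem}

The analytic input is the following result, in which $c$ denotes complex
conjugation. It is proved in a more precise form as Theorem \ref{nonvanishing}.

\begin{Theorem}\label{C}
Let $\pi$ be a tempered cuspidal automorphic representation of
$\mathrm{GL}_2(\A_K)$ whose central character has finite order, and suppose
that $\pi^c\not\cong\pi^\vee$. Then $L(1/2,\pi\otimes\chi)\neq0$ for infinitely
many characters $\chi$ of finite order of $\Gal(D_\infty/K)$.
\end{Theorem}

This applies equally to curves which are not defined over $F$.

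\begin{Theorem}\label{D}
Let $E'$ be a modular elliptic curve over the CM field $K$, with good ordinary
reduction at every prime above $p$. Then the $p$-adic $L$-function of $E'$ over
$K_\infty$ is nonzero. The same holds after twisting by any character of finite
order which is unramified outside $p$.
\end{Theorem}

To prove Theorem \ref{A} we leave the anticyclotomic extension by a finite
step, not an infinitesimal one. Theorem \ref{C} applies to the twist of $E$ by
a cyclotomic character $\psi$ of order $p$. The theorems of Gross--Zagier and
Kolyvagin type do not apply to $L(E/K,\chi\psi,s)$, but they do apply to the
product of these functions over all $\psi$ with $\psi^p=1$. This product is a
self-dual $L$-function over a larger totally real field, and we show that for
suitable $\chi$ it vanishes to order exactly $\nu$. We do not prove Mazur's
conjecture for $C_\infty$ itself, nor the nonvanishing of the $p$-adic height.

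Anticyclotomic first moments go back to Greenberg \cite{greenberg83} and
Rohrlich \cite{rohrlich-anti}. For base changes from $F$ they have been studied
by spectral methods by Templier \cite{templier} and, with cyclotomic twists
allowed, in a preprint of Van Order \cite{vanorder}. The latter states
nonvanishing results related to the base change case of Theorem \ref{C}, and
draws arithmetic consequences through divisibilities in main conjectures; we do
not use it. Our treatment of the error terms follows an idea of Holowinsky
\cite{holowinsky}, which is to take absolute values and sieve, using the
observation of Elliott--Moreno--Shahidi \cite{EMS} that Hecke eigenvalues are
small on average; compare also \cite{BM}. Recovering Hecke eigenvalues from
twisted moments is an idea of Luo--Ramakrishnan \cite{LR}, and Heegner points
over auxiliary totally real fields were used by Darmon--Tian \cite{DT}.

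The paper has three sections. In the first we bound sums of a multiplicative
function over the ideals in a ring class of large conductor. In the second we
use this bound to evaluate the first moment of central values and derivatives
over a coset of anticyclotomic characters. The main term is a value of the Asai
$L$-function at the edge of its critical strip. In the third section the
$p$-adic $L$-function is used to make several central values nonzero at once,
and the theorems on Selmer groups are deduced.

\subsection{Notation and conventions}
We write $\co=\co_F$. The letter $\ell$ denotes a prime of $F$, and $\fl$ a
prime of $K$. The absolute norm of an ideal, taken in the field to which it
belongs, is written $\N$, and $\tau$ is the divisor function on ideals of
$\co_K$. Complex conjugation is also denoted by a bar, and an ideal $\fa$ of
$K$ is \emph{ambiguous} if $\fa=\bar\fa$.

We fix embeddings of $\bar\Q$ into $\mathbf C$ and $\bar\Q_p$, and identify
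Galois characters of finite order with Hecke characters. Automorphic
$L$-functions have center $1/2$, and \emph{tempered} means tempered at every
place. An elliptic curve is \emph{modular} if it corresponds at every place to
a cuspidal automorphic representation of $\mathrm{GL}_2$. This representation
is then tempered, with trivial central character.

The letter $C$ denotes a positive constant, not always the same. It and all
implied constants may depend on $K$, $\p$, $\epsilon$ and on data declared to
be fixed, but never on the conductor of a ring class group.

\section{Ideals in a ring class}

\subsection{Ring class groups}

For $m\ge0$ set $\co_m=\co+\p^m\co_K$ and
$$
G_m=\A_K^\times/K^\times(K\otimes\R)^\times\A_F^\times\widehat\co_m^\times,
\qquad G_\infty=\varprojlim G_m .
$$
The map $\co_{K,\p}^\times/\co_\p^\times\to G_\infty$ has finite kernel and
cokernel. Hence the torsion subgroup $\Delta$ of $G_\infty$ is finite, of order
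$h$ say, and $\Gamma=G_\infty/\Delta\cong\Z_p^e$. By definition,
$\Gamma=\Gal(D_\infty/K)$. Write $\Delta_m$ for the image of $\Delta$ in $G_m$.

Let $\XX$ be the group of characters of finite order of $\Gamma$, and let
$\XX_m$ be the finite subgroup of those which factor through $G_m$. Thus
$\XX_m$ is dual to $G_m/\Delta_m$. The \emph{level} of $\chi$ is the least $n$
with $\chi\in\XX_n$; if $n\ge1$, the conductor of $\chi$ is then $\p^n\co_K$.
For $m\geq1$ the annihilator $\Gamma_m$ of $\XX_m$ is the image of
$1+\p^m\co_{K,\p}$ in $\Gamma$. So, with $e_0=\ord_\p(p)$,
\begin{equation}\label{power}
\Gamma_{m+e_0}=\Gamma_m^{\,p}\qquad\text{for all large }m.
\end{equation}

Every ideal $\fa$ of $K$ prime to $\p$ has an image in $G_\infty$, and
$\chi(\bar\fa)=\chi(\fa)^{-1}$ for $\chi\in\XX$. If $\fa$ is ambiguous then
$\fa^2$ comes from $F$. The image of $\fa$ therefore lies in $\Delta$, and
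$\chi(\fa)=1$ for every $\chi\in\XX$.

Throughout this section $q=\N\p^m$. Fix representatives, prime to $\p$, for the
ideal classes of $F$.

\begin{Lem}\label{class}
An ideal $\fa$ of $K$ which is prime to $\p$ and has trivial image in $G_m$ is
of the form $\alpha\ft\co_K$, where $\ft$ is one of the fixed representatives
and $\alpha\in K^\times\cap\co_{m,\p}^\times$.
\end{Lem}
\begin{proof}
Represent $\fa$ by a finite idele with $\p$-component $1$, and write this idele
as $\alpha tu$ with $\alpha\in K^\times$, $t$ a finite idele of $F$, and
$u\in\widehat\co_m^\times$. Changing $\alpha$ by an element of $F^\times$, we
may suppose that the ideal of $t$ is one of the representatives. Then
$\alpha=(t_\p u_\p)^{-1}\in\co_{m,\p}^\times$.
\end{proof}

\begin{Lem}\label{liouville}
Let $\fa$ be an integral ideal, prime to $\p$ and not ambiguous, whose image in
$G_m$ lies in $\Delta_m$. Then $\N\fa\gg q^{2/h}$.
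\end{Lem}
\begin{proof}
Write $\fa^h=\alpha\ft\co_K$ as in Lemma \ref{class}. Then $\alpha\notin F$, so
$(\alpha-\bar\alpha)\ft\co_K$ is a nonzero integral ideal, and it is divisible
by $\p^m$. As $|\alpha-\bar\alpha|\le2|\alpha|$ in every complex embedding, we
obtain $q^2\le4^d\,\N\fa^h$.
\end{proof}

Fix a multiplicative function $\lambda$ on the nonzero ideals of $\co_K$ such
that, for some $0<\kappa<1$,
\begin{equation}\label{small}
|\lambda(\fa)|\le\tau(\fa),\qquad
\sum_{\N\fl\le x}\frac{|\lambda(\fl)|^{3/2}}{\N\fl}
\le(1-\kappa)\log\log x+O(1).
\end{equation}
Put $U(y)=(1+y)^{-2}\log(2+1/y)$. The next two subsections contain the proof of
the following estimate.

\begin{Thm}\label{offdiagonal}
Fix an integral ideal $\fb$ of $K$ prime to $\p$. For large $m$,
$$
\sum_\fa\frac{|\lambda(\fa)|}{\N\fa^{1/2}}\,U\Big(\frac{\N\fa}{q^2}\Big)
\ll(\log q)^{-\kappa/2},
$$
where the sum is over the integral ideals $\fa$ prime to $\p$ such that
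$\fa\fb$ is not ambiguous and has image in $\Delta_m$.
\end{Thm}

\subsection{Reduction to lines}\label{lines}

By the unit theorem, each fractional ideal $\ft$ of $F$ is the product of one
of the fixed representatives and an element whose archimedean absolute values
are all comparable. Hence the number of points of a coset of $\ft$ in a cube of
volume $V$ in $F\otimes\R=\R^d$ is
\begin{equation}\label{count}
c_F\,V/\N\ft+O\big(1+(V/\N\ft)^{1-1/d}\big),
\end{equation}
where $c_F>0$ and the implied constant depend only on $F$. A cube centered at
the origin contains $O(V/\N\ft)$ nonzero points of $\ft$, since it contains
none unless $V\gg\N\ft$.

The ideals in Theorem \ref{offdiagonal} lie in at most $h$ classes of $G_m$. By
Lemma \ref{class}, each of them is of the form
$$
\fa_\alpha=\alpha\fm^{-1},\qquad 0\ne\alpha\in M=\fm\cap\co_{m,\p},
$$
for one of a bounded number of fractional ideals $\fm$ prime to $\p$. It
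suffices to treat one pair $(\fm,M)$. We shall use only that $M$ is an
$\co$-submodule of $\fm$ with
$$
M\co_K=\fm,\qquad [\fm:M]=q,\qquad M_\ell=\fm_\ell\ \text{ for }\ell\neq\p.
$$
These properties, and the set of ideals $\fa_\alpha$, are unchanged when $\fm$
and $M$ are scaled by an element of $K^\times$. We may therefore suppose that
$1\in M$ and that $\N\fa_\alpha$ takes its least value $Y_1=\N\fm^{-1}$ at
$\alpha=1$. Minkowski's theorem gives $Y_1\ll q$.

Fix $\delta\in K^\times$ with $\bar\delta=-\delta$, define
$\varphi:K\to F$ by $\varphi(\alpha)=(\alpha-\bar\alpha)/\delta$, and set
$$
\fc=M\cap F,\qquad\fs=\varphi(M),\qquad\fa_*=\fc\fm^{-1}.
$$
Then $\fc\supset\co$, the ideal $\fa_*$ is integral of norm at most $Y_1$, and
a comparison of covolumes gives
\begin{equation}\label{covolume}
\N\fc\cdot\N\fs\asymp q/Y_1.
\end{equation}

Let $Y\ge Y_1$ and put $R=C(Y/Y_1)^{1/(2d)}$, with $C$ large. If
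$\alpha\in M$ is not in $F$ and $\N\fa_\alpha\le Y$, then after multiplication
by a unit of $F$ we have $|\alpha|\le R$ in every embedding. The element
$s=\varphi(\alpha)$ is then a nonzero point of $\fs$ in a cube of side $O(R)$
centered at the origin. For each such $s$ choose $\beta\in M$ with
$\varphi(\beta)=s$. The corresponding $\alpha$ are among the elements
$\beta+t$, where $t$ lies in the set $B_s$ of points of $\fc$ in the cube of
side $2R$ centered at $-(\beta+\bar\beta)/2$. Put
$$
T=R^d/\N\fc\gg(Y/Y_1)^{1/2},\qquad \fg_s=\fa_\beta+\fa_* .
$$
Thus $\#B_s\ll T$, and for $t\in B_s$ the ideal $\fa_{\beta+t}$ is divisible by
$\fg_s$ and has norm $O(Y)$. By (\ref{covolume}),
\begin{equation}\label{total}
T\cdot R^d/\N\fs\asymp Y/q.
\end{equation}

\begin{Prop}\label{sieve}
If $q^{3/2}\le Y\le q^3$, then for each $s$ as above
$$
\sum_{t\in B_s}|\lambda(\fa_{\beta+t})|
\ll\tau(\fg_s)\,T\,(\log q)^{-2\kappa/3}(\log\log q)^C.
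$$
\end{Prop}

We postpone the proof to \S\ref{sieve section}.

\begin{proof}[Proof of Theorem \ref{offdiagonal}]
Consider first the ideals $\fa_\alpha$ with $\alpha\in\fc$. These have the form
$\fa_*\ft$ with $\ft$ an integral ideal of $F$. If any of them occurs in the
sum, then $\fa_*\fb$ is prime to $\p$, is not ambiguous, and has image in
$\Delta_m$. So $\N\fa_*\gg q^{2/h}$ by Lemma \ref{liouville}. As
$U(y)\ll y^{-\epsilon}$, the contribution of these ideals is
$$
\ll q^{2\epsilon}\,\frac{\tau(\fa_*)}{\N\fa_*^{1/2+\epsilon}}
\sum_\ft\frac{\tau(\ft\co_K)}{\N\ft^{1+2\epsilon}}\ll q^{2\epsilon-1/h}.
$$

Now let $S(Y)$ be the sum of $|\lambda(\fa)|$ over the ideals $\fa=\fa_\alpha$
with $\alpha\notin F$ and $\N\fa\le Y$. It is zero for $Y<Y_1$. Otherwise there
are $O(R^d/\N\fs)$ values of $s$, and (\ref{total}) gives
\begin{equation}\label{trivial}
S(Y)\ll Y^{1+\epsilon}/q .
\end{equation}
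To apply Proposition \ref{sieve} we must average $\tau(\fg_s)$. Since
$\varphi(s\fs^{-1}M)=s\co$, we have $s\fs^{-1}M\subset\co\beta+\fc$. Hence
$\fg_s$ divides $s\fs^{-1}\co_K$ as well as $\fa_*$, and
$$
\sum_s\tau(\fg_s)\le\sum_{\fd\mid\fa_*}\#\{s: s\in(\fd\cap\co)\fs\}
\ll\frac{R^d}{\N\fs}\sum_{\fd\mid\fa_*}\frac1{\N(\fd\cap\co)}
\ll\frac{R^d}{\N\fs}(\log\log q)^C .
$$
In the last step the sum is bounded by the product of $1+C/\N\ell$ over the
$O(\log q)$ primes $\ell$ dividing $\fa_*\cap\co$. It follows that
\begin{equation}\label{saving}
S(Y)\ll(Y/q)(\log q)^{-\kappa/2}\qquad(q^{3/2}\le Y\le q^3).
\end{equation}
The remaining ideals contribute $\ll\sum_Y S(Y)Y^{-1/2}U(Y/q^2)$, where $Y$
runs over the powers of $2$. By (\ref{trivial}), the terms with $Y<q^{3/2}$ or
$Y>q^3$ give $O(q^{-1/5})$. For the others use (\ref{saving}) and the bound
$\sum_Y(Y/q^2)^{1/2}U(Y/q^2)\ll1$.
\end{proof}

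\subsection{The sieve}\label{sieve section}

We now prove Proposition \ref{sieve}. It is a bound of the type due to Shiu
\cite{shiu}. Because we can afford to lose powers of $\log\log q$, a short
direct argument is available.

Write $\EE$ and $\PP$ for mean and probability as $t$ varies uniformly over
$B_s$. Put
$$
\fg=\fg_s,\qquad\fa(t)=\fa_{\beta+t}\,\fg^{-1},\qquad
Z=q^{1/8},\qquad u=(\log\log q)^2,\qquad z=Z^{1/u}.
$$
We have $T\gg q^{1/4}$ and, for large $q$, $\N\fa(t)\le Z^{25}$.

Call a prime $\ell$ of $F$ \emph{bad} if it ramifies in $K$ or divides one of
$\p$, $\fa_*\cap\co$, $s\fs^{-1}$, and \emph{good} otherwise. By
(\ref{total}) we have $\N(s\fs^{-1})\ll q^2$. Hence there are $O(\log q)$ bad
primes, and
\begin{equation}\label{mertens}
\sum_{\ell\ \mathrm{bad}}\frac1{\N\ell}+\sum_{z<\N\ell\le Z}\frac1{\N\ell}
\ll\log\log\log q.
\end{equation}

\begin{Lem}\label{density}
For an integral ideal $\fd$ of $K$, the set of $t\in\fc$ with $\fd\mid\fa(t)$
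is either empty or a coset of $(\fd\cap\co)\fc$. Let $g(\fd)$ be its density in
$\fc$. Then:
\begin{enumerate}
\item $\PP(\fd\mid\fa(t))=g(\fd)\big(1+O(q^{-1/(8d)})\big)$ whenever
$\N\fd\le Z$;
\item $g(\fd)=\prod_\ell g(\fd_\ell)$, where $\fd_\ell$ is the part of $\fd$
above $\ell$;
\item if $\ell$ is good then $g(\fd)=0$ for all multiples $\fd$ of $\ell\co_K$,
and if moreover $\ell\co_K=\fl\bar\fl$ then $g(\fl^i)=\N\fl^{-i}$ for all $i$.
\end{enumerate}
\end{Lem}
\begin{proof}
The condition on $t$ is that $\beta+t\in\fd\fg\fm$. For every $t\in\fc$ we have
$\fg\fm=(\beta+t)\co_K+\fc\co_K$, so the existence of a solution implies that
$\fd$ is prime to $\fa_*\fg^{-1}$. In that case
$\fc\cap\fd\fg\fm=(\fd\cap\co)\fc$, which proves the first assertion. Part (1)
now follows from (\ref{count}), and (2) from the Chinese remainder theorem.

Let $\ell$ be good, so that $\fg$ and $\fa_*$ are prime to $\ell$. If $\ell$
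divided $\fa(t)$ we should have $\beta+t\in\ell M_\ell$, and so
$\ell\mid s\fs^{-1}$, which is false. If $\ell$ splits, then
$\fc_\ell\to\fm_\fl$ is bijective, so $\beta+t\in\fl^i\fm_\fl$ has a solution
$t\in\fc$. This proves (3).
\end{proof}

Let $\cP$ be the set of primes of $K$ of norm at most $z$ which lie above good
split primes. Factor $\fa(t)=\fa'(t)\fa''(t)$, where $\fa'(t)$ is composed of
primes in $\cP$ and $\fa''(t)$ of primes outside $\cP$. As $\fg$ is prime to
$\cP$,
\begin{equation}\label{factor}
|\lambda(\fa_{\beta+t})|\le\tau(\fg)\,|\lambda(\fa'(t))|\,\tau(\fa''(t)).
\end{equation}

\begin{Lem}\label{moments}
We have $\EE\,\tau(\fa'(t))^6\ll(\log q)^C$ and
$\EE\,\tau(\fa''(t))^3\ll(\log\log q)^C$.
\end{Lem}
\begin{proof}
We use an argument of Landreau \cite{landreau}. Suppose $\N\fa\le Z^{25}$.
Starting from the prime factorization of $\fa$, merge any two factors whose
product has norm at most $Z$, for as long as this is possible. At the end at
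most one factor has norm $\le Z^{1/2}$. So there are at most $51$ factors, each
either prime or of norm at most $Z$. Therefore
$$
\tau(\fa)^6\ll\sum_{\fd\mid\fa,\ \N\fd\le Z}\tau(\fd)^{C}.
$$
Apply this to $\fa'(t)$ and $\fa''(t)$, and average using Lemma \ref{density}.
For each $\ell$, the sum of $\tau(\fd)^Cg(\fd)$ over the $\fd$ supported above
$\ell$ is $1+O(1/\N\ell)$. The product of these factors over $\N\ell\le Z$
gives the first bound. Only the primes appearing in (\ref{mertens}) contribute
to the second.
\end{proof}

\begin{Lem}\label{smooth}
We have $\EE\,|\lambda(\fa'(t))|^{3/2}\ll(\log q)^{-\kappa}(\log\log q)^C$.
\end{Lem}
\begin{proof}
Define a multiplicative function $\rho$ by
$|\lambda(\fa)|^{3/2}=\sum_{\fd\mid\fa}\rho(\fd)$. Then $|\rho|\le\tau^2$. In
this proof $\fd$ runs over ideals composed of primes in $\cP$, so that
$g(\fd)\le1/\N\fd$. We have
\begin{equation}\label{rankin}
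\sum_{\N\fd>Z/z}\frac{\tau(\fd)^2}{\N\fd}
\le e^{1-u}\sum_\fd\frac{\tau(\fd)^2}{\N\fd^{1-1/\log z}}
\ll e^{-u}(\log q)^C,
\end{equation}
where $e$ is for once the base of the logarithm. The right hand side is smaller
than any fixed power of $1/\log q$.

If $\N\fa'(t)>Z$, then $\fa'(t)$ has a divisor with norm in $(Z/z,Z]$. By Lemma
\ref{density}(1), the probability of this event is bounded by a constant times
(\ref{rankin}). The terms with $\N\fd>Z$ in $\sum_{\fd\mid\fa'(t)}\rho(\fd)$
occur only on this event, and their sum is at most $\tau(\fa'(t))^3$ in
absolute value. By the Cauchy--Schwarz inequality and Lemma \ref{moments}, they
contribute $O(1/\log q)$ to the mean. Average the other terms by Lemma
\ref{density}(1), and complete the resulting sum by (\ref{rankin}). This gives
$$
\EE\,|\lambda(\fa'(t))|^{3/2}=\sum_\fd\rho(\fd)g(\fd)+O(1/\log q).
$$
By Lemma \ref{density}(2) and (3), the sum is a product over the pairs
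$\{\fl,\bar\fl\}\subset\cP$, equal to
$$
\prod\Big(1+\frac{\rho(\fl)+\rho(\bar\fl)}{\N\fl}+O(\N\fl^{-2})\Big)
\ll\exp\Big(\sum_{\fl\in\cP}\frac{|\lambda(\fl)|^{3/2}-1}{\N\fl}\Big).
$$
The sum of $1/\N\fl$ over the nonsplit primes converges. So (\ref{small}) and
(\ref{mertens}) bound the last expression by
$(\log z)^{-\kappa}(\log\log q)^C$, and $\log z=(\log q)/8u$.
\end{proof}

Proposition \ref{sieve} follows from (\ref{factor}), H\"older's inequality with
exponents $3/2$ and $3$, and Lemmas \ref{moments} and \ref{smooth}.

\section{$L$-functions and first moments}

In this section we fix a tempered cuspidal automorphic representation $\pi$ of
$\mathrm{GL}_2(\A_K)$ whose central character $\omega$ has finite order. We
assume that one of the following holds:
\begin{itemize}
\item[(a)] $\pi^c\not\cong\pi^\vee$;
\item[(b)] $\pi$ is the base change of a cuspidal representation $\sigma$ of
$\mathrm{GL}_2(\A_F)$ with trivial central character.
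\end{itemize}
Let $\fn$ be the prime-to-$\p$ part of the conductor of $\pi$, and let
$\gamma(s)$ be the product of its archimedean $L$-factors. Write
$\sum\lambda(\fa)\N\fa^{-s}$ for $L(s,\pi)$ with the Euler factors above $\p$
removed.

\subsection{Coefficients and root numbers}

\begin{Lem}\label{EMS}
The function $\lambda$ satisfies \textup{(\ref{small})} with $\kappa=1/64$.
\end{Lem}
\begin{proof}
The first inequality holds because $\pi$ is tempered. Put
$x_\fl=|\lambda(\fl)|^2\in[0,4]$. For almost all $\fl$, $x_\fl-1$ is the Hecke
eigenvalue of the adjoint lift $\Ad\,\pi$ of Gelbart--Jacquet \cite{GJ}. At
$s=1$ the function $L(s,\pi\times\pi^\vee)$ has a simple pole, and
$L(s,\Ad\,\pi\times\Ad\,\pi)$ has a pole of order at least one \cite{JS2}. For
bounded coefficients $a_\fl$, the sums $\sum_{\N\fl\le x}a_\fl/\N\fl$ and
$\sum a_\fl\N\fl^{-1-1/\log x}$ differ by $O(1)$. Hence
$$
\sum_{\N\fl\le x}\frac{x_\fl-1}{\N\fl}=O(1),\qquad
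\sum_{\N\fl\le x}\frac{(x_\fl-1)^2}{\N\fl}\ge\log\log x+O(1).
$$
Now use the inequality $y^{3/4}\le1+\frac34(y-1)-\frac1{64}(y-1)^2$, which
holds on $[0,4]$ by Taylor's theorem.
\end{proof}

By a \emph{coset of type $(n,k)$}, where $1\le k\le n$, we mean a set
$\chi_0\XX_{n-k}$ with $\chi_0\in\XX$ of level $n$. All of its members have
level $n$. Choose $k_0\ge1$ so that $\omega$ is trivial on
$1+\p^{k_0}\co_{K,\p}$.

\begin{Lem}\label{root}
Fix $k\ge k_0$, let $n$ be large, and let $\chi\in\XX$ have level $n$. Then the
Euler factors of $\pi\otimes\chi$ above $\p$ are trivial, its conductor is
$\fn\p^{2n}$, and its root number is $W\chi(\fn)$, where $W$ is constant on
each coset of type $(n,k)$. In case \textup{(b)} the root number is
$W=\pm1$, and is independent of $\chi$ and $n$.
\end{Lem}
\begin{proof}
Fix a nontrivial additive character $\mathbf e$ of $\A_K/K$. Since
$\chi^{-1}=\chi^c$, we have $\varepsilon(1/2,\chi)^2=1$. The root number is
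therefore the product, over the places $v$ of $K$, of
$$
r_v=\varepsilon(1/2,\pi_v\otimes\chi_v,\mathbf e_v)/
\varepsilon(1/2,\chi_v,\mathbf e_v)^2 .
$$
At archimedean places $\chi_v$ is trivial. At a prime $v\nmid\p$ it is
unramified, and $r_v$ is $\chi(v)^{\ord_v\fn}$ times a constant.

Let $v\mid\p$. By \cite[Proposition 3.8]{JL}, once $\chi_v$ is sufficiently
ramified the $L$- and $\varepsilon$-factors of $\pi_v\otimes\chi_v$ are those
of $\omega_v\chi_v\oplus\chi_v$. This gives the Euler factors and the
conductor. By \cite[Lemme 4.16]{deligne} we have $r_v=\omega_v(y)^{-1}$, where
$y$ is any element such that $\chi_v(1+x)=\mathbf e_v(xy)$ whenever
$x^2\in\p^n\co_{K,v}$. Suppose that $y'$ belongs in the same way to another
character in the coset. Then $\mathbf e_v(x(y'-y))=1$ for
$x\in\p^{n-k}\co_{K,v}$, while $\p^n\co_{K,v}$ is the largest ideal on which
$x\mapsto\mathbf e_v(xy)$ is trivial. Hence $y'/y\equiv1\pmod{\p^k}$ and
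$\omega_v(y')=\omega_v(y)$.

In case (b) we have $\omega=1$, the ideal $\fn$ is ambiguous, and
$L(s,\pi\otimes\chi)=L(s,\pi^\vee\otimes\chi^{-1})$. The last claim follows.
\end{proof}

\subsection{The diagonal}

For an integral ideal $\fb$ of $K$ prime to $\p$, define
$$
D(s,\fb)=\sum_{\fa\fb\ \mathrm{ambiguous}}\lambda(\fa)\N\fa^{-s}.
$$

\begin{Prop}\label{diagonal}
The function $D(s,\fb)$ continues holomorphically to $\mathrm{Re}(s)>1/4$, with
polynomial growth in vertical strips. The numbers
$A(\fb)=\gamma(1/2)D(1/2,\fb)$ have the following properties.
\begin{enumerate}
\item $A(\co_K)\ne0$.
\item If $\fl\neq\bar\fl$ is prime to $\p\fb\bar\fb$, then
$A(\fb\bar\fl)=A(\fb)\,\N\fl^{-1/2}\big(\lambda(\fl)+O(\N\fl^{-1})\big)$.
\end{enumerate}
\end{Prop}
\begin{proof}
The series is an Euler product over the primes $\ell\ne\p$ of $F$, and each
factor converges absolutely for $\mathrm{Re}(s)>0$. If there is just one prime
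$\fl$ above $\ell$, the factor is $L(s,\pi_\fl)$. If $\ell\co_K=\fl\bar\fl$,
with the primes labelled so that $j=\ord_{\bar\fl}\fb-\ord_\fl\fb\ge0$, it is
\begin{equation}\label{local}
\sum_{i\ge0}\lambda(\fl^{i+j})\lambda(\bar\fl^{\,i})\,\N\ell^{-(2i+j)s}.
\end{equation}
Let $a_1,a_2$ and $b_1,b_2$ be the inverse roots, possibly zero, of the Euler
factors of $\pi$ at $\fl$ and $\bar\fl$. They have absolute value at most one.
For $j=0$ the sum (\ref{local}) equals
$$
(1-a_1a_2b_1b_2\N\ell^{-4s})\prod_{i,i'}(1-a_ib_{i'}\N\ell^{-2s})^{-1}.
$$
Thus no Euler factor of $D(s,\co_K)$ vanishes at $s=1/2$. These formulae also
show that the product of the factors of $D(s,\fb)$ outside a suitable finite
set $S$ is
$$
L^S(2s,\As\,\pi)\big/L^S(4s,\omega|_{\A_F^\times}),
$$
where $\As$ denotes the Asai $L$-function. The denominator converges absolutely
for $\mathrm{Re}(s)>1/4$.

By a theorem of Ramakrishnan \cite{ramakrishnan}, $L^S(s,\As\,\pi)$ is the
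standard $L$-function of an isobaric automorphic representation of
$\mathrm{GL}_4(\A_F)$. Its cuspidal constituents are unitary, as $\pi$ is
tempered. So $L^S(s,\As\,\pi)$ has polynomial growth in vertical strips, and
has no zeros on the line $\mathrm{Re}(s)=1$ \cite{JS1} and no poles off that
line. The same is true of its twist by the quadratic character $\eta$ of $K/F$.

We claim that it has no poles at all. A pole at $1+it$ would be a pole of
$$
L^S(s,\As\,\pi)L^S(s,\As\,\pi\otimes\eta)=L^S(s,\pi\times\pi^c),
$$
and so $\pi^c\otimes|\cdot|^{it}\cong\pi^\vee$ by \cite{JS2}. As $\omega$ has
finite order this forces $t=0$, which is excluded in case (a). In case (b) we
have $L^S(s,\As\,\pi)=L^S(s,\Ad\,\sigma)L^S(s,\eta)$, which is entire
\cite{GJ}. This proves the continuation and (1). For (2), divide (\ref{local})
with $j=1$ by the same expression with $j=0$.
\end{proof}

\subsection{Nonvanishing on cosets}

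For $\chi\in\XX$ of large level $n$, put
$Q=|d_K|\,\N\fn^{1/2}\,\N\p^{2n}$, where $d_K$ is the discriminant of $K$, and
$$
\Xi(s,\chi)=Q^s\gamma(1/2+s)L(1/2+s,\pi\otimes\chi).
$$
This function is entire and decays rapidly in vertical strips. By Lemma
\ref{root},
$$
\Xi(s,\chi)=W\chi(\fn)\,\overline{\Xi(-\bar s,\chi)}.
$$

\begin{Prop}\label{moment}
Fix $k\ge k_0$, $j\in\{0,1\}$, and an integral ideal $\fb$ prime to $\p$. As
$n\to\infty$ we have, uniformly over the cosets $\mathcal C$ of type $(n,k)$,
$$
\frac1{\#\mathcal C}\sum_{\chi\in\mathcal C}\chi(\fb)\,\Xi^{(j)}(0,\chi)
=\Big(A(\fb)+(-1)^jW\,\overline{A(\bar\fb\bar\fn)}+o(1)\Big)(\log Q)^j .
$$
\end{Prop}
\begin{proof}
Set
$$
I(\chi)=\frac1{2\pi i}\int_{(2)}\Xi(s,\chi)\frac{ds}{s^{j+1}}
=\sum_\fa\frac{\lambda(\fa)\chi(\fa)}{\N\fa^{1/2}}V\Big(\frac{\N\fa}{Q}\Big),
$$
where
$$
V(y)=\frac1{2\pi i}\int_{(2)}\gamma(1/2+s)\,y^{-s}\frac{ds}{s^{j+1}} .
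$$
We have $V(y)\ll U(y)$; for $y\le1$ this is seen by moving the contour to
$\mathrm{Re}(s)=-1/8$. The residue theorem and the functional equation give
$$
\chi(\fb)\,\Xi^{(j)}(0,\chi)=\chi(\fb)I(\chi)
+(-1)^jW\,\overline{\chi(\bar\fb\bar\fn)I(\chi)} .
$$
It is therefore enough to show, for each fixed $\fb$, that the mean of
$\chi(\fb)I(\chi)$ over $\mathcal C$ is $(A(\fb)+o(1))(\log Q)^j$.

Put $m=n-k$ and $q=\N\p^m$, so that $Q\asymp q^2$. The mean of $\chi(\fa\fb)$
over $\mathcal C$ is zero unless the image of $\fa\fb$ lies in $\Delta_m$, and
it is $1$ if $\fa\fb$ is ambiguous. By Theorem \ref{offdiagonal} and Lemma
\ref{EMS}, the terms in which $\fa\fb$ is not ambiguous contribute $o(1)$. The
others contribute
$$
\frac1{2\pi i}\int_{(2)}Q^s\gamma(1/2+s)D(1/2+s,\fb)\frac{ds}{s^{j+1}} .
$$
By Proposition \ref{diagonal} we may move the contour to
$\mathrm{Re}(s)=-1/8$, where the integral is $O(Q^{-1/8})$. The residue at
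$s=0$ is $A(\fb)$ if $j=0$, and $A(\fb)\log Q+O(1)$ if $j=1$.
\end{proof}

\begin{Thm}\label{nonvanishing}
Fix $k\ge k_0$. For all sufficiently large $n$, every coset of type $(n,k)$
contains a character $\chi$ such that
\begin{enumerate}
\item in case \textup{(a)}, $L(1/2,\pi\otimes\chi)\neq0$;
\item in case \textup{(b)}, $L(s,\pi\otimes\chi)$ vanishes to order exactly
$\nu$ at $s=1/2$, where $\nu\in\{0,1\}$ is defined by $W=(-1)^\nu$.
\end{enumerate}
\end{Thm}
\begin{proof}
In case (b), $A(\bar\fn)=A(\co_K)$ is real and nonzero. Taking $\fb=\co_K$ and
$j=\nu$ in Proposition \ref{moment}, we find a $\chi$ in the coset with
$\Xi^{(\nu)}(0,\chi)\ne0$. If $\nu=1$, then $\Xi(0,\chi)=0$ by the functional
equation.

In case (a), suppose that $\Xi(0,\chi)$ vanishes on every member of a sequence
of cosets with $n\to\infty$. After passing to a subsequence, the constants $W$
converge to some $W_\infty$. Proposition \ref{moment} gives
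$$
A(\fb)=-W_\infty\,\overline{A(\bar\fb\bar\fn)}
$$
for every $\fb$. Both sides are nonzero for $\fb=\co_K$. Dividing the identity
for $\fb=\bar\fl$ by this one, and using Proposition \ref{diagonal}(2), we find
that
$$
\lambda(\fl)=\overline{\lambda(\bar\fl)}+O(\N\fl^{-1})
$$
for almost all split $\fl$. Hence, as $s\to1^+$,
$$
\sum_\fl\lambda(\fl)\lambda(\bar\fl)\N\fl^{-s}
=\sum_\fl|\lambda(\fl)|^2\N\fl^{-s}+O(1)=\log\frac1{s-1}+O(1).
$$
So $L(s,\pi\times\pi^c)$ has a pole at $s=1$, and $\pi^c\cong\pi^\vee$ by
\cite{JS2}. This contradicts (a).
\end{proof}

Since $\XX$ contains characters of arbitrarily large level, this proves Theorem
\ref{C}.

\section{Selmer groups}

\subsection{The $p$-adic $L$-function}

Let $\mathcal G$ be the Galois group of the maximal abelian extension of $K$
unramified outside $p$.

\begin{Thm}[Haran \cite{haran}, Deppe \cite{deppe}]\label{padic}
Let $E'$ be a modular elliptic curve over $K$ with good ordinary reduction
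above $p$. There is an element $\LL\in\Z_p[[\mathcal G]]\otimes\bar\Q_p$, the
$p$-adic $L$-function of $E'$, such that for every character $\theta$ of finite
order of $\mathcal G$,
$$
\theta(\LL)\neq0\iff L(E'/K,\theta,1)\ne0 .
$$
\end{Thm}

Indeed, the interpolation formula expresses $\theta(\LL)$ as the $L$-value
multiplied by a nonzero constant and by factors
$1-\theta(v)^{\pm1}\alpha_v^{-1}$ at the primes $v\mid p$ where $\theta$ is
unramified. Here $\alpha_v$ is the unit root of Frobenius. These factors are
nonzero because $\alpha_v$ has complex absolute value $\N v^{1/2}$.

\begin{proof}[Proof of Theorem \ref{D}]
Let $\pi$ correspond to $E'$, and let $\theta$ be a character of finite order
of $\mathcal G$. Let $\psi$ be a character of finite order of
$\Gal(C_\infty/K)$, so that $\psi^c=\psi$. If $\pi\otimes\theta\psi$ fails to
satisfy (a), a comparison of central characters gives
$\psi^4=(\theta\theta^c)^{-2}$. Choose $\psi$ for which this is false. Theorem
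\ref{C} then provides $\chi\in\XX$ with $(\theta\psi\chi)(\LL)\ne0$, and
$\psi\chi$ factors through $\Gal(K_\infty/K)$.
\end{proof}

Theorem \ref{nonvanishing} treats one representation at a time. The next lemma
allows us to combine several.

\begin{Lem}\label{avoid}
Let $f\in\Z_p[[\Gamma]]\otimes\bar\Q_p$ be nonzero. There is an integer
$k\ge k_0$ such that, for arbitrarily large $n$, some coset of type $(n,k)$
contains no zero of $f$.
\end{Lem}
\begin{proof}
Replacing $f$ by a multiple of its norm, we may suppose that
$f\in\Z_p[[\Gamma]]$. By a theorem of Monsky \cite{monsky}, the zeros of $f$ in
$\XX$ lie in a finite union of sets $\{\chi:\chi(\gamma_i)=\zeta_i\}$, where
$1\neq\gamma_i\in\Gamma$ and $\zeta_i$ is a root of unity. Replacing each
$\gamma_i$ by a power, we may take $\zeta_i=1$. Choose a homomorphism
$\Gamma\to\Z_p$ which is nonzero on each $\gamma_i$, and compose it with a
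character of large order. This gives a nontrivial $\chi_1\in\XX$ with
$\chi_1(\gamma_i)\neq1$ for all $i$.

Choose $n_1$ so that $\chi_1\in\XX_{n_1}$ and (\ref{power}) holds for
$m\ge n_1$. Choose $b$ with $\Gamma^{p^b}\subset\Gamma_{n_1}$, and let
$k\ge\max(k_0,be_0)$. For large $a$, pick $\chi_0\in\XX$ with
$\chi_0^{p^a}=\chi_1$. Its level $n$ tends to infinity with $a$, and
$n\le n_1+ae_0$ by (\ref{power}). Hence
$$
\Gamma^{p^a}\subset\Gamma_{n_1+(a-b)e_0}\subset\Gamma_{n-k},
$$
so that $p^a$ kills $\XX_{n-k}$. Every $\chi\in\chi_0\XX_{n-k}$ thus satisfies
$\chi^{p^a}=\chi_1$, and therefore $\chi(\gamma_i)\ne1$ for all $i$.
\end{proof}

\subsection{Totally real base change}

We return to the curve $E_{/F}$, and let $\pi$ be the base change to $K$ of the
associated representation. It is cuspidal because $E$ has no complex
multiplication, and it satisfies (b).

If $\theta$ is a character of a finite abelian extension $L'/L$ of number
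fields containing $F$, write $s(L,\theta)$ and $r(L,\theta)$ for its
multiplicities in $X(L')\otimes\bar\Q_p$ and $E(L')\otimes\bar\Q$. These do not
depend on the choice of $L'$.

\begin{Thm}[Yuan--Zhang--Zhang, Nekov\'a\v r]\label{GZK}
Let $F'/F$ be a totally real extension over which $E$ is modular, let $K'/F'$
be a totally imaginary quadratic extension, and let $\chi'$ be a character of
finite order of $\A_{K'}^\times/K'^\times\A_{F'}^\times$. If
$L(E/K',\chi',s)$ vanishes to order $j\le1$ at $s=1$, then
$$
s(K',\chi')=r(K',\chi')=j.
$$
\end{Thm}
\begin{proof}
For $j=0$ see \cite[Theorem A]{nek2}. For $j=1$, the Gross--Zagier formula
\cite[Theorem 1.2]{YZZ} gives a CM point on a Shimura curve whose image in $E$
has nontorsion $\chi'$-component, and \cite[Theorem 3.2]{nek1} then gives the
result. The hypotheses on the Galois image in \cite{nek1} and \cite{nek2} hold
for every $p$, because $E$ has no complex multiplication.
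\end{proof}

Let $F'/F$ be abelian of odd degree. Then $F'$ is totally real, and $E$ is
modular over $F'$ by cyclic base change. Put $K'=KF'$, and for $\chi\in\XX$ put
$\chi'=\chi\circ\N_{K'/K}$. This character is trivial on $\A_{F'}^\times$. With
$\psi$ running over the characters of $\Gal(K'/K)$, we have
\begin{equation}\label{artin}
L(E/K',\chi',s)=\prod_\psi L(E/K,\chi\psi,s),\qquad
s(K',\chi')=\sum_\psi s(K,\chi\psi).
\end{equation}
If $\psi\ne1$ then $\pi\otimes\psi$ satisfies (a), since its conjugate and its
dual have the distinct central characters $\psi^2$ and $\psi^{-2}$.

\begin{proof}[Proof of Theorem \ref{A}]
Take for $F'$ the first layer of the cyclotomic $\Z_p$-extension of $F$. Let
$\LL$ be the $p$-adic $L$-function of $E$ over $K$. For $\psi\neq1$, let
$\LL_\psi\in\Z_p[[\Gamma]]\otimes\bar\Q_p$ be obtained by twisting $\LL$ by
$\psi$ and projecting to $\Gamma$, so that $\chi(\LL_\psi)=(\chi\psi)(\LL)$.
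Theorems \ref{C} and \ref{padic} show that $\LL_\psi\ne0$. Hence
$$
f=\prod_{\psi\neq1}\LL_\psi\neq0.
$$

Apply Lemma \ref{avoid} to $f$, and then Theorem \ref{nonvanishing}(2) to one
of the resulting cosets with $n$ large. We obtain a character $\chi\in\XX$ such
that
$$
\ord_{s=1}L(E/K,\chi,s)=\nu,\qquad L(E/K,\chi\psi,1)\ne0\quad\text{for all }
\psi\ne1 .
$$
By (\ref{artin}) and Theorem \ref{GZK}, $\sum_\psi s(K,\chi\psi)=\nu\le1$. The
sum has $p$ terms, so some character $\theta=\chi\psi$ of $\Gal(K_\infty/K)$
has $s(K,\theta)=0$.

Let $L$ be the field cut out by $\theta$. The curve $E$ is ordinary above $p$,
the extension $K_\infty/K$ is abelian, and $E(K_\infty)[p^\infty]$ is finite by
Serre's open image theorem. Under these conditions Greenberg's control theorem
\cite[Theorem 1]{greenberg03} asserts that
$$
X(K_\infty)_{\Gal(K_\infty/L)}\longrightarrow X(L)
$$
has finite kernel and cokernel. Therefore
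$X(K_\infty)\otimes_{\Lambda,\theta}\bar\Q_p=0$. The $\Lambda$-module
$X(K_\infty)$ is finitely generated, so by Nakayama's lemma its localization at
the kernel of $\theta$ vanishes. It is thus killed by a nonzero element
$f'\in\Lambda$.

By the same control theorem, $s(K,\theta)$ is bounded as $\theta$ varies over
the characters of finite order of $\Gal(K_\infty/K)$, and is zero unless
$\theta(f')=0$. Monsky's theorem shows that only $O(p^{(r-1)n})$ characters of
$\Gal(K_n/K)$ are zeros of $f'$. This gives the bound on the rank.
\end{proof}

\subsection{Primes of degree one}

Now suppose that $F_\p=\Q_p$. In this case Galois conjugation takes the place
of the $p$-adic $L$-function.

\begin{Prop}\label{degree one}
Let $E'$ be a modular elliptic curve over $K$ with associated representation
$\pi'$, and let $\psi$ be a Hecke character of finite order such that
$\pi'\otimes\psi$ satisfies \textup{(a)}. Then $L(E'/K,\chi\psi,1)\neq0$ for
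all but finitely many $\chi\in\XX$.
\end{Prop}
\begin{proof}
We have $\XX\cong\Q_p/\Z_p$. If $\chi$ has level $n$, the group it generates
therefore contains $\XX_{n-1}$ properly. So $\chi\XX_{n-k}$ consists of the
characters $\chi^a$ with $a\equiv1\pmod{p^b}$, for some $b\ge1$. By
(\ref{power}) we may fix $k$ so large that, for all large $n$, $p^b$ is
divisible by the $p$-part of the order of $\psi$. Each $\chi^a\psi$ is then a
Galois conjugate of $\chi\psi$.

By the rationality theorem for critical values \cite{hida}, the vanishing of
$L(E'/K,\theta,1)$ depends only on the Galois conjugacy class of $\theta$. The
claim now follows from Theorem \ref{nonvanishing}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The field $K'\cap D_\infty$ is abelian over $F$ and has odd degree over $K$,
and $c$ acts by inversion on its Galois group over $K$. It is therefore equal
to $K$, and $\Gal(F'D_n/K')\cong\Gal(D_n/K)$.

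By Proposition \ref{degree one}, Theorem \ref{nonvanishing}(2) and
(\ref{artin}), for each large $i$ there is a $\chi\in\XX$ of order $p^i$ such
that $L(E/K',\chi',s)$ vanishes to order exactly $\nu$ at $s=1$. Theorem
\ref{GZK} gives $s(K',\chi')=r(K',\chi')=\nu$. The characters of order $p^i$ in
$\XX$ are all conjugate, both over $\Q$ and over $\Q_p$, so the same equalities
hold for each of them. Summing over the $p^n$ characters of $\Gal(D_n/K)$
completes the proof.
\end{proof}

\end{document}
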